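\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{definition}{\begin{trivlist}
\item[\hskip \labelsep {\bfseries Definition}]}{\end{trivlist}}

\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\z}{{\bf z}}
\newcommand{\bt}{{\bf t}}
\newcommand{\p}{\partial}
\newcommand{\Conf}{{\rm Conf}_n}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sh}{{\mathsf S}}
\newcommand{\ball}{{\mathcal B}}
\newcommand{\cle}{CLE_\kappa}

\title{On the analyticity of the correlation functions for non-simple conformal loop ensembles}
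\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the whole-plane conformal loop ensemble ($\cle$) with $4<\kappa<8$. We prove that for every $n$, the $n$-point connectivities of its clusters are real analytic functions of the points. The same is true for the expectation of any local, conformally covariant observable with a finite moment of some order greater than one.
\end{abstract}

\section{Introduction}

The conformal loop ensemble ($\cle$), introduced by Sheffield \cite{Sheffield}, is a random countable collection of noncrossing loops. If $4<\kappa<8$, the loops touch themselves and each other. This range corresponds to the critical random-cluster model with cluster weight $4\cos^2(4\pi/\kappa)\in(0,4)$; see \cite{FK} for convergence of the interfaces when the weight is in $[1,4)$. We fix $\kappa\in(4,8)$ and write $\Gamma$ for the nested ensemble in the whole plane. Its law is M\"obius invariant \cite{GMQ}.

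The interior $\inter\gamma$ of a loop is the open set of points about which it has nonzero winding number. The \emph{cluster} $\Upsilon_\gamma$ is what remains of the closure of $\inter\gamma$ after removing the interiors of the loops nested in $\gamma$. It carries a natural measure $\nu_\gamma$ of dimension
\[ d=2-\frac{(8-\kappa)(3\kappa-8)}{32\kappa}. \]
This measure was constructed by Miller and Schoug \cite{MSch} and identified with Minkowski content by Miller and Yuan \cite{MY}. Let $\Conf$ be the set of $n$-tuples of distinct points of $\C$. Following \cite{ACSW}, the $n$-point connectivity $G_n$ is defined on $\Conf$ by
\begin{equation}\label{green}
 \E\Big[\sum_{\gamma\in\Gamma}\nu_\gamma(dz_1)\cdots\nu_\gamma(dz_n)\Big]=G_n(\z)\,d\z .
\end{equation}
It is the continuum version of the probability that $n$ given points lie in one cluster.

Conformal field theory treats $G_n$ as a correlation function, and in particular predicts that it is real analytic. For $n=2,3$, M\"obius covariance determines $G_n$ up to a constant, and the normalized three-point constant was found in \cite{ACSW}. For $n\ge4$, covariance leaves an unknown function of $n-3$ cross-ratios. Conformally covariant limits of the lattice connectivities were constructed for $\kappa=6$ in \cite{Camia} and for $\kappa=16/3$ in \cite{CF2}, and the first terms of short-distance expansions are in \cite{CF1}. Four-point functions have been studied by bootstrap methods since \cite{PRS}. Exact expansions were recently given for two points in a disk \cite{JSW} and proposed for four points on the sphere \cite{Full}; see also \cite{Boot}. We have not found in the literature a result that gives even differentiability for general $n$, for any $\kappa$. In this paper we show that the density in \eqref{green} exists and is real analytic for all $n\ge2$ and all $\kappa\in(4,8)$. We do not treat $\kappa\le4$ or domains with boundary.

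Regularity is better understood for marked points on the boundary, where $SLE$ martingales lead to differential equations \cite{PW,Cai}. In that setting one can prove differentiability by H\"ormander's theorem, or by differentiating under an expectation as in \cite{JL}. No such equation is known for the interior points in \eqref{green}, and the corresponding field theory is in general not unitary.

Our proof moves the marked points by changing the conformal structure in $N$ small disks far away from them. Most of the effect of each change on the loops near the marked points can be computed, provided that the disk is surrounded by a suitable pocket of the exploration. In that case the change only multiplies the law of those loops by a Gaussian density, which is holomorphic in the parameter of the change. A positive fraction of the disks are surrounded in this way, except with probability $e^{-cN}$. Taking one finite difference in each such disk shows that frequencies of order $N$ have amplitude $e^{-cN}$, and this characterizes analytic functions. Conformal variations of loop measures have been used before to obtain Ward identities \cite{Doyon,BJ}. The count of the surrounded disks uses a near-independence argument for the free field from \cite{GM}; see \cite{HL} for a related use in $\cle$.

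We end this introduction with examples. Section \ref{defs} contains the main theorem and derives it from three lemmas. Two of these are Gaussian estimates, proved in Section \ref{estimates}, and the third is proved in Section \ref{matchsec}. Section \ref{momentsec} proves the moment bound that is needed for the examples.

\subsection{Examples}\label{examples}

\begin{itemize}
\item {\bf Connectivities.} Let $\mathcal P$ be a partition of $\{1,\ldots,n\}$ with no singletons. Consider the random measure on $\Conf$
\[ X_{\mathcal P}(d\z)=\sum_{(\gamma_A)}\ \prod_{A\in\mathcal P}\ \prod_{j\in A}\nu_{\gamma_A}(dz_j), \]
where the sum is over all assignments of distinct loops to the blocks. Then $\E[X_{\mathcal P}]$ has a real analytic density $G_{\mathcal P}$. The partition with one block gives $G_n$. In the random-cluster model, primal and dual clusters alternate with the level of nesting. The conclusion also holds if we only sum over assignments in which all the levels have the same parity.

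\item {\bf Nesting statistics.} For $A\subset\{1,\ldots,n\}$ with $2\le|A|\le n-1$, let $N_A(\z)$ be the number of loops whose interior contains $z_j$ exactly when $j\in A$. If $\Theta$ is a function of polynomial growth, then
\[ \z\longmapsto\E\big[\Theta\big((N_A(\z))_A\big)\big] \]
is real analytic on $\Conf$. In particular, every probability in the joint law of these counts is real analytic.
\end{itemize}

\section{Definitions and Preliminaries}\label{defs}

Let $O\subset\C$ be open, and let $\psi$ be an orientation-preserving homeomorphism of $\C$ that is conformal on $O$. We say that $\psi$ \emph{matches} $\Gamma$ with $\Gamma'$ on $O$ if there is a bijection $\gamma\mapsto\gamma'$, from the loops of $\Gamma$ whose interiors meet $O$ to the loops of $\Gamma'$ whose interiors meet $\psi(O)$, that preserves nesting and satisfies
\[ \psi(O\cap\inter\gamma)=\psi(O)\cap\inter\gamma'. \]

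\begin{definition}
An \emph{observable} with exponents $d_1,\ldots,d_n\in\R$ is a complex Radon measure $X=X(\Gamma)$ on $\Conf$, depending measurably on $\Gamma$, with the following property. Suppose that $O,\psi$ are as above, and that $\Gamma,\Gamma'$ are coupled ensembles whose laws are absolutely continuous with respect to whole-plane $\cle$. Then almost surely on the event that $\psi$ matches them on $O$, the restriction of $X(\Gamma')$ to $\psi(O)^n$ is the image under $\psi$ of
\[ 1\{\z\in O^n\}\prod_{j=1}^n|\psi'(z_j)|^{d_j}\,X(\Gamma)(d\z). \]
\end{definition}

\begin{theorem}\label{main}
Let $4<\kappa<8$, and let $X$ be an observable. Suppose there exists $p>1$ such that $\E[|X|(\mathcal K)^p]<\infty$ for all compact $\mathcal K\subset\Conf$. Then $\E[X]$ has a real analytic density on $\Conf$.
\end{theorem}

To apply the theorem we need the following lemma, which we prove in Section \ref{momentsec}.

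\begin{lemma}\label{moments}
If $K\subset\C$ is compact and $\delta>0$, then
\[ \#\{\gamma:\diam\gamma\ge\delta,\ \gamma\cap K\ne\emptyset\}\qquad\mbox{and}\qquad\sum_{\diam\gamma\ge\delta}\nu_\gamma(K) \]
have finite moments of all orders.
\end{lemma}

\begin{corollary}
The functions in Section \ref{examples} are real analytic on $\Conf$.
\end{corollary}

\begin{proof}
A matching maps $\Upsilon_\gamma\cap O$ onto $\Upsilon_{\gamma'}\cap\psi(O)$ and preserves differences of nesting levels. By \cite[Theorem 1.2]{MY}, $\nu_\gamma$ is a fixed multiple of the $d$-dimensional Minkowski content of $\Upsilon_\gamma$. Minkowski content is local and transforms with the factor $|\psi'|^d$, so $X_{\mathcal P}$ and its parity version are observables with $d_j=d$. On a compact subset of $\Conf$, the loops that contribute have diameters bounded below, because $\mathcal P$ has no singletons. Hence Lemma \ref{moments} gives the moment condition.

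In the second example, $\Theta((N_A(\z))_A)\,d\z$ is an observable with $d_j=2$. A loop counted by $N_A(\z)$ surrounds two of the points and meets the convex hull of all of them, so Lemma \ref{moments} applies again. The theorem shows that the expectation agrees almost everywhere with an analytic function. A fixed point is almost surely on no loop, so the counts are almost surely constant near each fixed $\z$. By dominated convergence the expectation is continuous, and the agreement holds everywhere.
\end{proof}

We will use the construction of $\Gamma$ from the Gaussian free field (GFF). Let $\chi=\sqrt\kappa/2-2/\sqrt\kappa$, and let $\Prob$ be the law of the whole-plane GFF $h$ modulo $2\pi\chi$. This law is invariant under translation and scaling. Let $\eta_z^L,\eta_z^R$ be the flow lines of $h$ from $z$ with angles $\pm\pi/2$. The following facts are from \cite{IG4}; see also \cite[Section 1.4.1]{DMS} and \cite[Section 1.4.3]{GHM} for the whole-plane curve, and \cite{Sheffield} and \cite[Section 2.3]{GMQ} for the loops. Statements about a point $z$ hold almost surely for each fixed $z$.

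\begin{itemize}
\item[(F1)] Let $W$ be a domain whose complement has nonempty interior. The flow lines from $z\in W$, stopped on leaving $W$, are determined by $h|_W$. Suppose that $h,h'$ are coupled fields with laws absolutely continuous with respect to $\Prob$, that $\psi$ is a homeomorphism of $\C$ which is conformal on $W$ with $\arg\psi'$ single-valued, and that
\[ h=h'\circ\psi-\chi\arg\psi'\quad\mbox{on }W. \]
Then $\psi$ maps the stopped flow lines of $h$ from $z$ to those of $h'$ from $\psi(z)$. (Given its harmonic part, a GFF restricted to $W$ is a GFF on $W$. Theorems 1.1 and 1.2 of \cite{IG4} characterize its flow lines by conformally covariant conditions and show that the field determines them. They do not require $W$ to be simply connected.)

\item[(F2)] The curves $\eta_z^L,\eta_z^R$ go to infinity and touch infinitely often without crossing. The components of the complement of their union are called \emph{pockets}. A pocket is enclosed by an arc of each curve, and it can be recognized from initial segments that contain these arcs. It is a \emph{past} or a \emph{future} pocket according to the side of $\eta_z^L$ on which it lies. Both kinds occur.

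\item[(F3)] The field determines a continuous space-filling curve $\eta:\R\to\C$, parametrized by area. It visits $z$ at a single time $\tau_z$, and these times are dense in $\R$ as $z$ ranges over any fixed countable dense set. The boundary of $\eta(-\infty,\tau_z]$ is $\eta_z^L\cup\eta_z^R$, and the components of its complement are the future pockets. For every $t$ and every component $\Lambda$ of $\C\setminus\eta(-\infty,t]$, there is a closed interval $I$ with $\eta(I)=\overline\Lambda$ and $\eta^{-1}(\Lambda)\subset I$.

\item[(F4)] For $t<\tau_z$, let $D_z(t)$ be the component of $\C\setminus\eta(-\infty,t]$ that contains $z$. The \emph{branch} $\eta_z$ is obtained from $\eta|_{(-\infty,\tau_z]}$ by skipping the intervals on which $D_z$ is constant. The branches form the branching $SLE_\kappa(\kappa-6)$ that generates $\Gamma$, as follows. At certain times $\p D_z$ lies entirely on the left side of the branch, and at others entirely on the right side. Consider the arcs traced between a last time of one kind and the next time of the other kind. These are initial arcs of the loops surrounding $z$, in order of nesting. At the end of such an arc, $D_z$ is the component of the interior of the loop that contains $z$. Arcs for two different target points belong to the same loop exactly when they start with a common segment. Every closed arc of a loop that avoids its starting time lies on a branch with rational target, and distinct loops share no arc.
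\end{itemize}

By (F2), there are two fixed concentric disks such that, with positive probability, a future pocket of $0$ contains the smaller closed disk and is enclosed before the flow lines leave the larger one. After translating and scaling, we obtain $\rho\in(0,1/2)$ and a point $w$ in the annulus $\{\rho<|z|<1/2\}$ such that the following event $\mathcal E$ has positive probability: \emph{the flow lines from $w$, before leaving the annulus, enclose a future pocket containing $\overline B(0,\rho)$}. By (F1), $\mathcal E$ depends only on the field in the annulus. We fix $\rho$ and $w$, and also a nonzero smooth function $b:\C\to[0,1]$ with compact support in $B(0,1/2)$.

We now define the deformations. Let $R$ be a closed square, divided into $N=k^2$ squares with side $2r$ and centers $x_1,\ldots,x_N$. Let
\[ V_i=B(x_i,\rho r),\qquad A_i=B(x_i,r/2)\setminus\overline V_i,\qquad b_i(z)=b\Big(\frac{z-x_i}{\rho r}\Big). \]
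Note that $\int b_i=\beta/N$, where $\beta>0$ depends on $R$ but not on $N$. For $S\subset\{1,\ldots,N\}$, let $W_S=\C\setminus\bigcup_{i\in S}\overline V_i$. We call $i$ \emph{shielded} for a field $f$ if $f(x_i+r\,\cdot)\in\mathcal E$, and we write $\sh=\sh(f)$ for the set of shielded indices. It depends only on $f$ restricted to the annuli $A_i$.

Fix $u\in\C$ with $|u|=1$. For $\bt\in\C^N$ with $\|\bt\|:=\max|t_i|\le1/2$, let
\[ \mu_\bt=u\sum_i t_ib_i,\qquad \varphi_\bt(z)=z+\mathcal C(1-\mu_\bt\mathcal S)^{-1}\mu_\bt,\qquad\sigma_\bt=\mathcal C(1-\mu_\bt\mathcal S)^{-1}\p\mu_\bt . \]
Here $\mathcal Cg(z)=\pi^{-1}\int g(x)(z-x)^{-1}\,dA(x)$, and $\mathcal S=\p\,\mathcal C$ is the Beurling transform. Then $\varphi_\bt$ is a smooth diffeomorphism of $\C$ with $\bar\p\varphi_\bt=\mu_\bt\,\p\varphi_\bt$ and $\p\varphi_\bt=e^{\sigma_\bt}$; see \cite[Chapter 5]{AIM}. Both $\varphi_\bt$ and $\sigma_\bt$ are holomorphic in $\bt$. Since $\mathcal S$ is an isometry of $L^2$ and $\|\p b_i\|_2=\|\p b\|_2$,
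\begin{equation}\label{sigma}
 \|\nabla\sigma_\bt\|_2\le C\,\|\bt\|\sqrt N .
\end{equation}
Also $(1-\mu_\bt\mathcal S)^{-1}\mu_\bt-\mu_\bt$ is supported in $R$ and has $L^2$ norm $O(\|\bt\|^2)$. Therefore, for $z$ in a compact subset of $\C\setminus R$,
\begin{equation}\label{taylor}
 \varphi_\bt(z)=z+\mathcal C\mu_\bt(z)+O(\|\bt\|^2)=z+O(\|\bt\|),\qquad\varphi_\bt'(z)=1+O(\|\bt\|),
\end{equation}
uniformly in $N$.

For real $\bt$, let $\Prob_\bt$ be the law of
\begin{equation}\label{pullback}
 f=h\circ\varphi_\bt-\chi\im\sigma_\bt ,
\end{equation}
where $h$ has law $\Prob$. Solving \eqref{pullback} for $h$ gives a field $h^\bt(f)$ and a loop ensemble $\Gamma^\bt(f)$. Under $\Prob_\bt$, the latter is a whole-plane $\cle$.

The theorem rests on the next three lemmas. Their constants do not depend on $N$, $R$ or $u$. The first two are proved in Section \ref{estimates} and the third in Section \ref{matchsec}.

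\begin{lemma}\label{density}
For each $q\in(1,\infty)$ there exist $s_0>0$ and $C<\infty$ with the following property. Suppose $s\le s_0$, $S\subset\{1,\ldots,N\}$, and $\bt^0\in\R^N$ vanishes on $S$ with $\|\bt^0\|\le s$. Then there is a holomorphic map $\zeta\mapsto L_\zeta$ from $\{\zeta\in\C^S:\|\zeta\|<s\}$ into $L^q(\Prob_{\bt^0})$ such that
\[ \|L_\zeta\|_q\le e^{CsN}. \]
For real $\zeta$, $L_\zeta$ is a probability density, and $f|_{W_S}$ has the same law under $L_\zeta\,\Prob_{\bt^0}$ as under $\Prob_{\bt^0+\zeta}$.
\end{lemma}

\begin{lemma}\label{many}
There exist $\alpha,c,s_1>0$ such that $\Prob_\bt\{|\sh|<\alpha N\}\le2e^{-cN}$ for all real $\bt$ with $\|\bt\|\le s_1$.
\end{lemma}

\begin{lemma}\label{match}
Let $S,\bt^0$ and a real $\zeta$ be as in Lemma \ref{density}, and let $\bt=\bt^0+\zeta$. Suppose that $f,f^0$ are coupled fields that agree on $W_S$, with laws absolutely continuous with respect to $\Prob_\bt,\Prob_{\bt^0}$. Then almost surely on the event $\{S\subset\sh(f^0)\}$, the map $\varphi_\bt\circ\varphi_{\bt^0}^{-1}$ matches $\Gamma^{\bt^0}(f^0)$ with $\Gamma^\bt(f)$ on $\varphi_{\bt^0}(\C\setminus R)$.
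\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=\E[X]$ and $q=p/(p-1)$. We identify $\C^n$ with $\R^{2n}$ and extend the dot product of $\R^{2n}$ bilinearly to $\C^{2n}$. Fix $\y^0\in\Conf$, and write $\ball_\delta$ for the closed ball of radius $\delta$ about $\y^0$. Fix one such ball $\mathcal K\subset\Conf$. For $\lambda>0$ and a unit vector $\omega\in\R^{2n}$, let
\[ F=\int_{\mathcal K}e^{P(\y)}\,m(d\y),\qquad P(\y)=i\lambda\,\omega\cdot(\x-\y)-\lambda\,(\x-\y)\cdot(\x-\y). \]
This is the FBI transform of $1_{\mathcal K}\,m$. A compactly supported distribution is real analytic near $\y^0$ if and only if its FBI transform is $O(e^{-c\lambda})$ for some $c>0$, uniformly for $\x$ near $\y^0$ and all $\omega$; see \cite{Sj} or \cite[Section V.2]{BCH}. By compactness of the sphere, it suffices to prove this bound for $\omega$ near a given $\omega^0$.

\medskip
\noindent{\bf Step 1:} Choice of the constants.
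\medskip

Let $\theta=e^{-10/\alpha}$, with $\alpha$ as in Lemma \ref{many}. The rational function $x\mapsto\sum_j\overline{\omega_j^0}/(y_j^0-x)$ is not identically zero. Hence we can choose $x^0\notin\{y_1^0,\ldots,y_n^0\}$ and the unit number $u$ so that
\[ a:=\omega^0\cdot v(x^0,\y^0)>0,\qquad\mbox{where}\quad v(x,\y)=\Big(\frac{u}{\pi(y_j-x)}\Big)_{j\le n}. \]
Choose a square $R$ centered at $x^0$, a number $\delta>0$ and a neighborhood $U$ of $\omega^0$ such that $\ball_{2\delta}\subset\mathcal K\cap(\C\setminus R)^n$ and
\[ |\omega\cdot v(x,\y)-a|\le\theta a,\qquad x\in R,\ \y\in\ball_\delta,\ \omega\in U. \]
From now on $\omega\in U$ and $\x\in\ball_{\delta/4}$. Constants do not depend on $\x,\omega,\lambda$ or $N$.

For real $\bt$ and $\y\in\ball_{\delta}$, let
\[ \Phi_\bt(\y)=(\varphi_\bt(y_j))_{j\le n}\in\R^{2n},\qquad J_\bt(\y)=\prod_j|\varphi_\bt'(y_j)|^{d_j}. \]
We extend these holomorphically to small complex $\bt$ by replacing $\overline{\varphi_\bt}$ with $\overline{\varphi_{\bar\bt}}$. If $s$ is small and $\|\bt\|\le s$, then \eqref{taylor} gives
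\begin{equation}\label{close}
 |\Phi_\bt(\y)-\y|\le Cs\le\delta/4,\qquad C^{-1}\le|J_\bt(\y)|\le C.
\end{equation}
The part of $\omega\cdot(\Phi_\bt(\y)-\y)$ that is linear in $\bt$ is $\sum_i t_i\int b_i(x)\,\omega\cdot v(x,\y)\,dA(x)$. Therefore
\[ \Big|\omega\cdot(\Phi_\bt(\y)-\y)-\frac{\beta a}N\sum_i t_i\Big|\le\beta a\theta s+Cs^2. \]
The real part of the quadratic term of $P(\Phi_\bt(\y))$ is at most $\lambda|\im\Phi_\bt(\y)|^2\le C\lambda s^2$. It follows that
\begin{equation}\label{phase}
 \re\Big[P(\Phi_\bt(\y))+\frac{i\lambda\beta a}N\sum_it_i\Big]\le\lambda\beta a\theta s+C_1\lambda s^2 .
\end{equation}
We fix $s\le\min\{s_0,s_1\}$ so small that \eqref{close} holds, that $2\pi C_1s\le\beta a\theta/2$, and that the bound in Lemma \ref{density} is at most $e^{N/2}$.

For large $\lambda$, we can choose a perfect square $N$ such that
\[ \epsilon:=\frac{\pi N}{\lambda\beta a}\in[\theta s/2,\ \theta s]. \]
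Then $N\ge c\lambda$, and the right-hand side of \eqref{phase} is at most $(2\pi+1/2)N$.

\medskip
\noindent{\bf Step 2:} Splitting according to the shielded disks.
\medskip

Let $\bt\in\{0,\epsilon\}^N$. Define a measure $X^\bt$ on $\ball_\delta$ by requiring that $\Phi_\bt$ map $J_\bt X^\bt$ to $X(\Gamma^\bt)$ restricted to $\Phi_\bt(\ball_\delta)$. By \eqref{close}, $\ball_{\delta/2}\subset\Phi_\bt(\ball_\delta)\subset\ball_{2\delta}$. Hence the norm of $|X^\bt|(\ball_\delta)$ in $L^p(\Prob_\bt)$ is bounded by a constant. Since $|e^P|\le e^{-\lambda\delta^2/16}$ outside $\ball_{\delta/2}$,
\[ F=\E_\bt\Big[\int_{\ball_\delta}e^{P\circ\Phi_\bt}J_\bt\,dX^\bt\Big]+O(e^{-c\lambda}). \]
Let $F_S(\bt)$ be this expectation restricted to the event $\{\sh=S\}$. By H\"older's inequality and Lemma \ref{many}, the event $\{|\sh|<\alpha N\}$ contributes $O(e^{-cN})$. All of this is uniform in $\bt$, so we may average:
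\begin{equation}\label{split}
 F=\sum_{|S|\ge\alpha N}\ 2^{-N}\sum_{\bt\in\{0,\epsilon\}^N}F_S(\bt)+O(e^{-c\lambda}).
\end{equation}

\medskip
\noindent{\bf Step 3:} Cancellation.
\medskip

Fix $S$, and write $\bt=\bt^0+\zeta$ with $\bt^0$ vanishing on $S$ and $\zeta\in\{0,\epsilon\}^S$. By Lemma \ref{density}, we can couple $f$ with law $\Prob_\bt$ and $f^0$ with law $L_\zeta\Prob_{\bt^0}$ so that they agree on $W_S$. Then $\sh(f)=\sh(f^0)$. On the event that this set equals $S$, Lemma \ref{match}, the definition of an observable and the chain rule give $X^\bt(f)=X^{\bt^0}(f^0)$. Therefore
\[ F_S(\bt^0+\zeta)=\E_{\bt^0}\Big[L_\zeta\int_{\ball_\delta}e^{P\circ\Phi_{\bt^0+\zeta}}\,J_{\bt^0+\zeta}\,dX^{\bt^0};\ \sh=S\Big]. \]
Neither the measure $X^{\bt^0}$ nor the event depends on $\zeta$. So the right-hand side extends to a holomorphic function of $\zeta\in\C^S$ with $\|\zeta\|<s$. Let $H(\zeta)$ be this function multiplied by $\exp\{i(\pi/\epsilon)\sum_it_i\}$, where $\bt=\bt^0+\zeta$. Since $\pi/\epsilon=\lambda\beta a/N$, \eqref{phase} and H\"older's inequality give
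\[ |H(\zeta)|\le Ce^{(2\pi+1)N}\le Ce^{8N},\qquad\|\zeta\|<s. \]
For $\bt\in\{0,\epsilon\}^N$, the multiplier is $(-1)^{\#\{i:\,t_i=\epsilon\}}$. Hence, up to sign, $\sum_{\zeta\in\{0,\epsilon\}^S}F_S(\bt^0+\zeta)$ is the mixed difference of $H$ with step $\epsilon$ in each of its $|S|$ variables. By the Schwarz lemma, a holomorphic function $g$ on $\{|z|<s\}$ satisfies $|g(\epsilon)-g(0)|\le2(\epsilon/s)\sup|g|$. Applying this in each variable, we get
\[ \Big|2^{-|S|}\sum_{\zeta\in\{0,\epsilon\}^S}F_S(\bt^0+\zeta)\Big|\le C\,\theta^{|S|}\,e^{8N}. \]
We now average over $\bt^0$ and sum over the at most $2^N$ sets $S$ in \eqref{split}. The total is at most $C(2e^8\theta^\alpha)^N\le Ce^{-N}$. As $N\ge c\lambda$, this proves that $F=O(e^{-c\lambda})$.
\end{proof}

\section{Estimates}\label{estimates}

We will use the following fact twice. The functions $\re z^k,\im z^k$, $k\ge1$, are orthogonal for the Dirichlet energy in every disk centered at $0$. Hence restriction from a disk to the concentric disk with $\varrho$ times its radius, as a map between spaces of harmonic functions with the energy norm, has squared Hilbert--Schmidt norm
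\begin{equation}\label{HS}
 2\sum_{k\ge1}\varrho^{2k}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{density}]
Under every $\Prob_\bt$, the additive constant modulo $2\pi\chi$ is uniform and independent of the rest of the field. So it suffices to work modulo all constants. For real $\bt$, the pullback of the Dirichlet energy by $\varphi_\bt$ is
\[ \mathcal D_\bt(g)=\frac1{2\pi}\int\frac{4\,|\bar\p g-\mu_\bt\,\p g|^2}{1-|\mu_\bt|^2}\,dA . \]
Under $\Prob_\bt$, the field $f$ is the standard Gaussian for $\mathcal D_\bt$ plus the function $\mathfrak m_\bt=-\chi\im\sigma_\bt$.

Let $\mathcal H$ be the space of functions of finite energy modulo constants, with the inner product $\langle\cdot,\cdot\rangle$ given by $\mathcal D_{\bt^0}$. On the disks $V_i$, $i\in S$, this is the usual energy. Let $\Pi_0$ be the orthogonal projection onto $\bigoplus_{i\in S}H_0^1(V_i)$. Then $\Pi_1=1-\Pi_0$ projects onto the functions that are harmonic in these disks. Let $Tg$ be the restriction of $(2\pi)^{-1/2}\nabla g$ to the union of the disks $B(x_i,\rho r/2)$, $i\in S$. As an operator from $\mathcal H$ to $L^2$, $\|T\|\le1$, and by \eqref{HS}, $\|T\Pi_1\|_{HS}^2\le N$.

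For $\bt=\bt^0+\zeta$ we have
\[ \mathcal D_\bt(g)=\langle(1+B)g,g\rangle,\qquad B=T^*MT, \]
where $M$ is multiplication by a symmetric matrix function. On $V_i$, the entries of $M$ are rational in $\zeta_i$ and vanish at $\zeta_i=0$. So $M$ extends holomorphically to $\|\zeta\|<s$, with $\|M\|\le Cs$. We complexify $\mathcal H$, extend $\langle\cdot,\cdot\rangle$ bilinearly, and set
\[ K=\Pi_1\big[B-B\,\Pi_0(1+\Pi_0B\Pi_0)^{-1}\Pi_0B\big]\Pi_1 . \]
This has the form $(T\Pi_1)^*M'(T\Pi_1)$ with $\|M'\|\le Cs$. Therefore $K$ is holomorphic in $\zeta$ with values in the trace class, and
\[ \|K\|\le Cs,\qquad\|K\|_{\rm tr}\le CsN. \]
We also extend $\mathfrak m_\bt$ holomorphically, as $-\chi(\sigma_\bt-\overline{\sigma_{\bar\bt}})/2i$. By \eqref{sigma}, $\mathfrak a=\mathfrak m_\bt-\mathfrak m_{\bt^0}$ has norm at most $Cs\sqrt N$ in $\mathcal H$.

Under $\Prob_{\bt^0}$, $g=f-\mathfrak m_{\bt^0}$ is the standard Gaussian of $\mathcal H$. Define
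\[ L_\zeta=\det(1+K)^{1/2}\exp\Big\{-\tfrac12\langle Kg,g\rangle+\langle(1+K)\mathfrak a,g\rangle-\tfrac12\langle(1+K)\mathfrak a,\mathfrak a\rangle\Big\}, \]
where the square root is $\exp\{\frac12{\rm tr}\log(1+K)\}$. For real $\zeta$, this is the density of the Gaussian law with mean $\mathfrak a$ and covariance $(1+K)^{-1}$. Test functions with mean zero and support in $W_S$ correspond to vectors in the range of $\Pi_1$. By the Schur complement formula,
\[ \Pi_1(1+K)^{-1}\Pi_1=\Pi_1(1+B)^{-1}\Pi_1 . \]
Hence $f|_{W_S}$ has the same mean and covariance under $L_\zeta\Prob_{\bt^0}$ as under $\Prob_\bt$.

For complex $\zeta$, the two deterministic factors of $L_\zeta$ are bounded by $e^{CsN}$. If $s$ is so small that $4q\|K\|\le1$, then
\[ \E_{\bt^0}\big[e^{-q\langle(\re K)g,g\rangle}\big]=\det(1+2q\re K)^{-1/2}\le e^{2q\|K\|_{\rm tr}}, \]
\[ \E_{\bt^0}\big[e^{2q\re\langle(1+K)\mathfrak a,g\rangle}\big]\le e^{2q^2\|(1+K)\mathfrak a\|^2}. \]
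The Cauchy--Schwarz inequality now gives $\|L_\zeta\|_q\le e^{CsN}$. The exponent in $L_\zeta$ is holomorphic with values in every $L^{q'}$, $q'<\infty$. Together with the same bound for $2q$ in place of $q$, this shows that $L_\zeta$ is holomorphic with values in $L^q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{many}]
We first take $\bt=0$. On the disjoint disks $B(x_i,r)$, write $f=\mathfrak h+\sum_i f_i$, where $\mathfrak h$ is harmonic in each disk and the $f_i$ are independent zero-boundary fields, independent of $\mathfrak h$. Let
\[ e_i=\frac1{2\pi}\int_{B(x_i,3r/4)}|\nabla\mathfrak h|^2\,dA . \]
Then $\sum_i e_i$ is a quadratic form in the standard Gaussian, given by an operator $K$ with $0\le K\le1$. By \eqref{HS}, ${\rm tr}\,K\le3N$. Hence
\[ \E\Big[\exp\Big\{\frac14\sum_ie_i\Big\}\Big]=\det(1-K/2)^{-1/2}\le e^{3N/2}. \]
So, except with probability $e^{-N}$, we have $\sum_i e_i\le10N$, and then $e_i\le20$ for at least $N/2$ indices.

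Given $\mathfrak h$, the events $\{i\in\sh\}$ are independent. Suppose $e_i\le20$. We may take $\mathfrak h(x_i)\in[0,2\pi\chi)$. Multiplying $\mathfrak h$ by a cutoff gives a function in $H^1_0(B(x_i,r))$ that equals $\mathfrak h$ on $A_i$ and has energy at most a constant $C_2$. By scaling, $C_2$ does not depend on $r$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[ \Prob\{i\in\sh\mid\mathfrak h\}\ge e^{-C_2}\,p_0^2=:p_1, \]
where $p_0$ is the probability of $\mathcal E$ for a zero-boundary GFF in the unit disk. We have $p_0>0$, since $\Prob(\mathcal E)>0$ and the law of the field on the annulus is absolutely continuous with respect to the zero-boundary one. With $\alpha=p_1/4$, the binomial tail bound gives $\Prob\{|\sh|<\alpha N\}\le2e^{-c'N}$ for some $c'>0$.

For general $\bt$ with $\|\bt\|<s$, we use Lemma \ref{density} with $q=2$, $\bt^0=0$ and $S=\{1,\ldots,N\}$. Since $\sh$ depends only on $f|_{W_S}$,
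\[ \Prob_\bt\{|\sh|<\alpha N\}\le e^{CsN}\,(2e^{-c'N})^{1/2}. \]
The lemma follows by taking $s$ small.
\end{proof}

\section{Proof of Lemma \ref{match}}\label{matchsec}

We may assume that $S$ is nonempty. Let
\[ h=h^{\bt^0}(f^0),\qquad h'=h^\bt(f),\qquad\psi=\varphi_\bt\circ\varphi_{\bt^0}^{-1},\qquad W=\varphi_{\bt^0}(W_S). \]
The laws of $h$ and $h'$ are absolutely continuous with respect to $\Prob$. Since $\mu_\bt=\mu_{\bt^0}$ on $W_S$, the map $\psi$ is conformal on $W$, and there $\log\psi'=(\sigma_\bt-\sigma_{\bt^0})\circ\varphi_{\bt^0}^{-1}$. By \eqref{pullback} and $f=f^0$ on $W_S$,
\begin{equation}\label{same}
 h=h'\circ\psi-\chi\arg\psi'\quad\mbox{on }W.
\end{equation}
We work on the event $\{S\subset\sh(f^0)\}$.

Let $i\in S$. By Lemma \ref{density}, $f^0|_{A_i}$ is the restriction of a field whose law is absolutely continuous with respect to $\Prob$. We apply (F1) to the map $\varphi_{\bt^0}$, which is conformal on $A_i$. It shows that the flow lines of $h$ from $\varphi_{\bt^0}(x_i+rw)$, before leaving $\varphi_{\bt^0}(A_i)\subset W$, enclose a future pocket $\Lambda_i$ with
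\[ \varphi_{\bt^0}(\overline V_i)\subset\Lambda_i,\qquad\overline\Lambda_i\subset\varphi_{\bt^0}(B(x_i,r/2)). \]
By \eqref{same} and (F1), $\psi(\Lambda_i)$ is a future pocket for $h'$. The sets $\overline\Lambda_i$ are disjoint, and they do not meet $O:=\varphi_{\bt^0}(\C\setminus R)$.

Let $\eta$ be the space-filling curve of $h$, and let $\tilde\eta$ be the image under $\psi^{-1}$ of the space-filling curve of $h'$. We parametrize both by area, with time $0$ at the same point of $\Q^2\cap O$. By (F3), each curve fills $\overline\Lambda_i$ during a single interval. Call these intervals $I_i$ and $\tilde I_i$.

Let $Z=\Q^2\setminus\bigcup_i\overline\Lambda_i$ and $z\in Z$. Then $\tau_z\notin I_i$, so the open set $\Lambda_i$ is either contained in $\eta(-\infty,\tau_z]$ or disjoint from it. In both cases it misses the boundary of $\eta(-\infty,\tau_z]$. Hence the flow lines $\eta_z^L,\eta_z^R$ avoid every $\Lambda_i$, and so they never leave $W$. By (F1), $\psi$ maps them onto the full flow lines of $h'$ from $\psi(z)$. By (F2) and (F3), the sets filled by $\eta$ and by $\tilde\eta$ before reaching $z$ are the same. Comparing areas, we see that the two curves visit $z$ at the same time.

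The times $\tau_z$, $z\in Z$, are dense in the complement of $\bigcup_i I_i$, and also in the complement of $\bigcup_i\tilde I_i$. By continuity, $I_i=\tilde I_i$, and $\eta=\tilde\eta$ outside the interiors of these intervals. On $I_i$, both curves fill $\overline\Lambda_i$.

Now let $z\in\Q^2\cap O$. At the start of $I_i$, the set $\Lambda_i$ is a component of the complement of the past, and it does not contain $z$. So if $I_i$ comes before $\tau_z$, then $D_z$ is constant on $I_i$ for both curves. It follows that the two curves have the same domains $D_z(t)$ and the same branch to $z$.

The description in (F4) is invariant under orientation-preserving homeomorphisms. It recovers, from the branches to the points of $\Q^2\cap O$, the loops that surround these points, their order of nesting, and the components of their interiors that meet $O$. Every loop whose interior meets $O$ surrounds such a point. Therefore $\psi$ matches the two ensembles on $O$. \qed

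\section{Proof of Lemma \ref{moments}}\label{momentsec}

We use three known results. Here $o^\infty(\epsilon)$ denotes a quantity that decays faster than every power of $\epsilon$.

\begin{itemize}
\item[(a)] \cite[Proposition 3.4 and Remark 3.9]{GHM} Except with probability $o^\infty(\epsilon)$, every segment of $\eta$ in $B(0,5)$ with diameter at least $\epsilon^{1/2}$ contains a disk of radius $\epsilon$.

\item[(b)] \cite[Proposition 1.4]{MY} Consider nested $\cle$ in the unit disk. Fix $\delta',a>0$ and a compact subset $K'$ of the disk. Except with probability $o^\infty(\epsilon)$, every cluster $\Upsilon_\gamma$ with diameter at least $\delta'$ satisfies $\nu_\gamma(B(z,\epsilon))\le\epsilon^{d-a}$ for all $z\in\Upsilon_\gamma\cap K'$.

\item[(c)] \cite[Lemma 2.9 and Theorem 1.1]{GMQ} Stop the sequence of loops surrounding a fixed point at a stopping time. Given the last loop and the loops outside it, the bounded components of its complement contain independent copies of $\cle$. By summing over loops and using inversion invariance, we get the following version. If $\gamma$ is chosen from the counting measure on $\Gamma$, then given $\gamma$ and the loops inside it, the unbounded component of its complement contains a $\cle$.
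\end{itemize}

By scaling, translation invariance and covering, we may take $\delta=1$ and $K=\overline B(0,1)$.

\medskip
\noindent{\bf The number of loops.} Let $\epsilon$ be a small dyadic number, and assume the event in (a). Consider a loop of diameter at least $1$ that meets $K$. By (F4), it has an arc in $B(0,4)$ of diameter at least $1/4$ that lies on a branch $\eta_w$. Split this arc into two consecutive pieces, each of diameter at least $1/8$.

While $\eta$ traces the second piece, it fills a disk of radius $\epsilon$ in $B(0,5)$. This disk contains a point $z\in\epsilon\mathbb Z^2$. As $z$ has not been separated from $w$ when the second piece starts, the first piece lies on $\eta_z$. The first pieces of distinct loops on the same branch $\eta_z$ are traced in nonoverlapping time intervals. In each of these intervals $\eta$ fills a disk of radius $\epsilon$ in $B(0,5)$, so there are $O(\epsilon^{-2})$ of them. There are also $O(\epsilon^{-2})$ choices of $z$. Thus the number of loops is $O(\epsilon^{-4})$ except with probability $o^\infty(\epsilon)$, and it has moments of all orders.

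\medskip
\noindent{\bf The mass of one cluster.} Let $\mathcal G$ be the set of loops in $\overline B(0,3)$ with diameter in $[1,2)$. By the previous step, $|\mathcal G|$ has all moments. For $0<r\le1$, let
\[ M_r=\max_{\gamma\in\mathcal G}\nu_\gamma(\overline B(0,r)). \]
We claim that for all $a\in(0,1)$ and $q<\infty$,
\begin{equation}\label{onecluster}
 \|M_r\|_q\le C\,r^{d-a}.
\end{equation}

Let $E$ be the event that some loop in $B(0,R_0)\setminus\overline B(0,6)$ surrounds $0$. A $\cle$ in the disk has arbitrarily small loops surrounding the origin. By (c) and the distortion theorem, we can therefore fix $R_0$ so that $E$ has conditional probability at least $1/2$ given any $\gamma\in\mathcal G$ and the loops inside it. Hence for $x>0$,
\begin{align}
 \Prob\{M_r>x\}&\le2\,\E\big[\#\{\gamma\in\mathcal G:\nu_\gamma(\overline B(0,r))>x\};\,E\big]\nonumber\\
 &\le2\,\big\||\mathcal G|\big\|_2\ \Prob\big(\{M_r>x\}\cap E\big)^{1/2}.\label{palm}
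\end{align}

Among the components containing $0$ of the interiors of loops, let $D$ be the largest one contained in $B(0,R_0)$. Given $D$, the loops in $D$ form a nested $\cle$. On $E$, we have $B(0,6)\subset D$. A conformal map of $D$ onto the unit disk that fixes $0$ then sends $\overline B(0,3)$ into $\overline B(0,1/2)$, with derivative bounded above and below there. In particular, it sends the loops of $\mathcal G$ to loops with diameter at least a fixed $\delta'$.

For $t\ge1$, we apply (b) with $\epsilon=rt^{-1/2}$. The image of $\overline B(0,r)$ can be covered by $O(t)$ disks of radius $\epsilon/2$. By conformal covariance of the cluster measures, we get $M_r\le Ct\,r^{d-a}$ on $E$, except with probability $o^\infty(1/t)$, uniformly in $r$. Combining this with \eqref{palm} proves \eqref{onecluster}.

\medskip
\noindent{\bf The sum over clusters.} Let
\[ Z_r=\sum_{1\le\diam\gamma<2}\nu_\gamma(\overline B(0,r)). \]
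Only loops in $\mathcal G$ contribute, so $Z_r\le|\mathcal G|\,M_r$ and $\|Z_r\|_q\le Cr^{d-a}$ for all $q$. In particular $\E[Z_1]<\infty$, and translation invariance gives $\E[Z_r]=r^2\,\E[Z_1]$. For $q\ge1$, the Cauchy--Schwarz inequality now gives
\[ \E[Z_r^q]\le\E[Z_r]^{1/2}\,\E[Z_r^{2q-1}]^{1/2}\le C\,r^{\,dq+1-\frac d2-a(q-\frac12)}. \]
Since $d<2$, we can take $a$ so small that $\|r^{-d}Z_r\|_q\le Cr^c$ with $c>0$. By scaling, the mass given to $K$ by the clusters with diameter in $[2^k,2^{k+1})$ has the law of $r^{-d}Z_r$ with $r=2^{-k}$. Summing the $L^q$ norms over $k\ge0$ finishes the proof. \qed

\end{document}
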